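\documentclass[11pt,reqno]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The smallest singular value of random regular digraphs\\ of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
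\maketitle

\begin{abstract}
Fix $d\ge3$, and let $A_n$ be uniformly distributed over the $n\times n$ matrices with entries in $\{0,1\}$ whose row and column sums all equal $d$. We prove that for every $t\ge0$,
\[
\lim_{n\to\infty}\P\Big(s_n(A_n)\le \frac{d}{\sqrt{d-1}}\cdot\frac tn\Big)=1-e^{-t-t^2/2}.
\]
Thus Edelman's law for Gaussian matrices already holds with three ones in each row and column. More generally, for every $|z|<\sqrt d$, the smallest singular values of $A_n-zI$, suitably scaled, have the same joint limit law as those of a real or complex Gaussian matrix. The entries of the corresponding singular vectors are asymptotically Gaussian. We also determine the order and the asymptotic law of $s_n(A_nM)$ for every deterministic invertible matrix $M$.
\end{abstract}

\section{Introduction}

We write $s_1(B)\ge\dots\ge s_n(B)$ for the singular values of an $n\times n$ matrix $B$. The last of them,
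\[
s_n(B)=\min_{\|x\|=1}\|Bx\|,
\]
governs the conditioning of linear systems with matrix $B$. Bounding it for shifts of $B$ is also the main difficulty in the study of non-Hermitian spectra.

For independent entries this quantity is well understood. Let $\Gamma_n$ have i.i.d.\ standard Gaussian entries in $\F=\R$ or $\C$. Edelman \cite{Ed} proved that
\begin{equation}\label{edelman}
\lim_{n\to\infty}\P\big(\sqrt n\,s_n(\Gamma_n)\le t\big)=
\begin{cases}1-e^{-t-t^2/2},&\F=\R,\\ 1-e^{-t^2},&\F=\C.\end{cases}
\end{equation}
Rudelson and Vershynin \cite{RV} obtained a lower bound of the same order for subgaussian entries, and Tao and Vu \cite{TV} showed that \eqref{edelman} is universal for i.i.d.\ entries with enough moments. Che and Lopatto \cite{CL} extended universality to sparse matrices with $n^{\eps}$ nonzero entries per row.

Less is known under combinatorial constraints. For a $0/1$ matrix $Q_n$ with independent rows of sum $d=pn$, the order of $s_n(Q_n)$ was found in \cite{Tran,LLY}. Following work of Letwin and Polavarapu \cite{LP} on independent entries, Shi, Yu and Yu \cite{SYY} gave two-sided bounds for $s_n(Q_nM)$ with $M$ deterministic. When $d$ is bounded, $Q_n$ typically has zero columns. To have invertibility at bounded degree one also fixes the column sums, and arrives at the adjacency matrix $A_n$ of a random $d$-regular digraph.

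Cook \cite{Cook} and Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY1} proved that $A_n$ is invertible with high probability when $\min(d,n-d)\to\infty$. The latter authors \cite{LLTTY2} proved the bound $s_n(A_n-zI)\ge n^{-6}$ for a wide range of large $d$, with a failure probability that tends to zero as $d\to\infty$. Jain, Sah and Sawhney \cite{JSS} obtained a lower bound of the optimal order when $d$ is proportional to $n$. For fixed $d\ge3$, invertibility was proved by Huang \cite{Hu} and M\'esz\'aros \cite{Me} by reduction modulo primes. Very recently He and Huang \cite{HH} proved the oriented Kesten--McKay law, according to which the eigenvalues of $A_n$ fill the disc of radius $\sqrt d$.

For undirected regular graphs of fixed degree, local laws and edge universality were established in \cite{HY,HMY}, and bulk universality appears in the recent preprint \cite{OAI}. Those results concern a symmetric ensemble, and we do not use them. To our knowledge, neither the order of $s_n(A_n)$ nor its limit law was known for any fixed $d\ge3$.

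In this paper we determine both, for $A_n$ and for all its shifts inside the limiting spectrum. From now on $d\ge3$ is fixed, and $A_n$ is uniform over the $n\times n$ matrices with entries in $\{0,1\}$ and all row and column sums equal to $d$.

\begin{theorem}\label{main}
Fix $z\in\C$ with $|z|<\sqrt d$. Let $\F=\R$ if $z$ is real and $\F=\C$ otherwise, and put
\[
\kappa=\frac{\sqrt{d(d-1)(d-|z|^2)}}{d^2-|z|^2}.
\]
For every fixed $r\ge1$, the following hold as $n\to\infty$.
\begin{enumerate}
\item The vector $\big(\kappa n\,s_{n+1-l}(A_n-zI)\big)_{l\le r}$ has the same limit in distribution as $\big(\sqrt n\,s_{n+1-l}(\Gamma_n)\big)_{l\le r}$. In particular, $\P\big(\kappa n\,s_n(A_n-zI)\le t\big)$ converges to the right side of \eqref{edelman}.
\item Let $v_1,\dots,v_r\in\F^n$ be corresponding orthogonal right singular vectors of norm $\sqrt n$. The empirical distribution of the points $(v_1(j),\dots,v_r(j))$, $j\in[n]$, converges weakly in probability to the standard Gaussian measure on $\F^r$. The same holds for the left singular vectors.
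\end{enumerate}
\end{theorem}

\begin{remark}
At $z=0$ we have $\kappa=\sqrt{d-1}/d$, which gives the formula in the abstract. Since $s_1(A_n)=d$, the condition number satisfies
\[
\P\Big(\frac{s_1(A_n)}{s_n(A_n)}\le t\sqrt{d-1}\,n\Big)\longrightarrow\exp\Big(-\frac1t-\frac1{2t^2}\Big),\qquad t>0.
\]
The assumption $d\ge3$ is necessary, since for $d=2$ the matrix is singular with high probability. We do not use \cite{Hu,Me}, so our argument also gives a new proof of asymptotic invertibility. It applies without change to digraphs without loops. It gives no rate of convergence, and it does not treat degrees growing with $n$.
\end{remark}

\subsection{An application: products with deterministic matrices}

Theorem \ref{main} lets us answer the question of \cite{LP,SYY} at bounded degree. Let $P_\perp=I-\one\one^T/n$. With $\Gamma_n$ real, define a Gaussian matrix with the same row and column sums as $A_n$ by
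\[
\widehat A_n=\frac dn\one\one^T+\frac{d}{\sqrt{(d-1)n}}\,P_\perp\Gamma_nP_\perp .
\]

\begin{theorem}\label{product}
Let $M_n$ be any deterministic invertible real $n\times n$ matrices, and put
\[
m_n=\sqrt n\,\|M_n^{-1}P_\perp\|_{\HS}+n^{-1/2}\|M_n^{-1}\one\|.
\]
Then the sequence $\log\big(m_ns_n(A_nM_n)\big)$ is tight. Moreover, for every bounded continuous $f$,
\[
\E f\big(m_ns_n(A_nM_n)\big)-\E f\big(m_ns_n(\widehat A_nM_n)\big)\longrightarrow0 .
\]
\end{theorem}

\begin{remark}
Thus $s_n(A_nM_n)$ is of order $1/m_n$. Unlike the upper bound of \cite{SYY} for the dense matrix $Q_n$, this needs no assumption on the stable rank of $M_n^{-1}$.
\end{remark}

\subsection{Outline of the proof}

Delete $k$ random rows of $A_n-zI$, and evaluate the null vectors of the remaining rows at the positions of the deleted nonzero entries. This gives a random subspace $\mathcal V$ of a space of fixed dimension. We show that $\mathcal V$ is asymptotically uniform on the Grassmannian. As in \cite{TV}, the smallest singular values can then be read off from a random submatrix of the inverse.

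First we eliminate the rows one at a time. The successive Schur complements are described by a Markov chain of orthogonal projections. (For independent entries, projections are also followed in this way in \cite{LP}.) A Lyapunov function keeps the diagonals of these projections stable until only a bounded number of rows remain. This shows that there are $O(1)$ singular values of size $O(1/n)$ and that their singular vectors are delocalized.

Next we show that these vectors are locally Gaussian, with left and right vectors independent. Here we adapt the entropy and heat flow method of Backhausz and Szegedy \cite{BS}, who treated almost eigenvectors of undirected regular graphs.

It follows that a limit law of $\mathcal V$ is invariant under all rotations that preserve a certain subspace $W$. By switching two edges, it is also invariant under a transposition of coordinates that moves $W$. Together these symmetries force the law to be uniform.

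\subsection{Organization}
Section 2 fixes the notation and the model. Section 3 analyses the elimination process, and Section 4 proves that almost null vectors are Gaussian. Theorems \ref{main} and \ref{product} are proved in Section 5.

\section{Preliminaries}

\subsection{Notation}
We fix $d,z,\F,\kappa$ as in Theorem \ref{main} and put $B=A_n-zI$. The Euclidean and operator norms are both denoted by $\|\cdot\|$, and $\e_a$ is a standard basis vector. Sets in subscripts denote restrictions. The constants $C,c$ depend only on $d$ and $z$. An \emph{$\F$-Gaussian} vector is a centered Gaussian vector that is circularly symmetric if $\F=\C$. Random variables $\xi_{n,L}$ are called \emph{negligible} if
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\P(|\xi_{n,L}|>\eps)=0\qquad\text{for all }\eps>0 .
\]

\subsection{The configuration model}
The set of \emph{slots} is $\cS=\{1,\dots,d\}$ if $z=0$ and $\cS=\{0,1,\dots,d\}$ otherwise. Put $D=|\cS|$. There are two \emph{types} of slots: slot $0$ is \emph{diagonal} and the others are \emph{ordinary}. Define
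\[
w_0=-z,\quad q_0=\frac{(d-1)|z|^2}{d^2-|z|^2},\qquad w_s=1,\quad q_s=\frac{d-|z|^2}{d^2-|z|^2}\quad(1\le s\le d).
\]
For $s\in\cS$ we have
\begin{equation}\label{q}
q_s>0,\qquad \sum_sq_s=1,\qquad q_s(1-q_s)=\kappa^2|w_s|^2,\qquad \theta:=\max_{s\ne t}\frac{q_s}{1-q_t}<1 .
\end{equation}
We write $\sqrt q$ for the unit vector $(\sqrt{q_s})_{s\in\cS}$.

Let $E=[n]\times\cS$. An element $e=(j,s)$ is a half-edge of the column $j(e)=j$. It inherits the type of $s$ and the numbers $w_e=w_s$, $q_e=q_s$. A \emph{configuration} assigns to each row $i$ a tuple $T_i=(e(i,s))_{s\in\cS}$ such that $e(i,0)=(i,0)$ and the map $(i,s)\mapsto e(i,s)$ permutes $[n]\times[d]$. With $j(i,s)=j(e(i,s))$, the associated matrix is given by
\[
(Bx)_i=\sum_{s\in\cS}w_sx_{j(i,s)} .
\]
Call a configuration \emph{simple} if $j(i,1),\dots,j(i,d)$ are distinct for every $i$. A uniform configuration is simple with probability bounded away from zero, and conditionally on this event $B$ has the law of $A_n-zI$; see \cite{Wo}. Hence tightness, negligibility and convergence to zero in probability pass from uniform configurations to $A_n$.

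A configuration is also a $D$-regular bipartite multigraph between rows and columns with edge set $E$. The expected number of its cycles of any fixed length is bounded.

\subsection{Entropy}
We write $\mathsf H$, $h$, $\mathsf I$ and $\mathsf J$ for Shannon entropy, differential entropy, mutual information and Fisher information. The geometric Brascamp--Lieb inequality has the following entropic form \cite{Ba,CC}. If orthogonal projections $Q_s$ and numbers $c_s>0$ satisfy $\sum c_sQ_s=I$, then
\begin{equation}\label{BL}
h(Z)\le\sum_sc_s\,h(Q_sZ)
\end{equation}
for every $Z$ with finite entropy and second moment. We also use de Bruijn's identity $\frac{d}{d\tau}h(Z+\sqrt\tau g)=\frac12\mathsf J(Z+\sqrt\tau g)$ for $\tau>0$, where $g$ is an independent standard real Gaussian vector \cite{CT}.

\subsection{Gaussian matrices}
For fixed $r$, the vector $(\sqrt n\,s_{n+1-l}(\Gamma_n))_{l\le r}$ converges in distribution to a vector in $(0,\infty)^r$; see \cite{RR}. Also, $\|\Gamma_n^{-1}\|^2_{\HS}/n$ is tight and $\sum_{l>L}(\sqrt n\,s_{n+1-l}(\Gamma_n))^{-2}$ is negligible; see \cite{Sz}.

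\section{Row-by-row elimination and the approximate inverse}

In this section the configuration is uniform.

\subsection{A Markov chain of projections}
Put $\rho_s=\sqrt{(1-q_s)/(D-1)}$, so that $\rho\in\R^{\cS}$ is a unit vector. Define isometries $J_c,J_r:\F^n\to\F^E$ by
\[
(J_cx)_e=\sqrt{q_e}\,\frac{w_e}{|w_e|}\,x_{j(e)},\qquad (J_ry)_{e(i,s)}=\rho_sy_i .
\]
By \eqref{q}, $J_r^*J_c=\kappa'B$ with $\kappa'=\kappa/\sqrt{D-1}$. The projection $\Pi=J_rJ_r^*$ is block diagonal, with block $\rho\rho^T$ on each $T_i$.

Let $\cC\subset\F^E$ consist of the vectors that are constant on each type. Both $\Pi$ and $J_cJ_c^*$ preserve $\cC$, and $\Pi|_{\cC}$ does not depend on the configuration. Let $P_n$ be the deterministic orthogonal projection that equals $J_cJ_c^*$ on $\cC^\perp$ and $I-\Pi$ on $\cC$. The Hermitian matrix $H=I-\Pi-P_n$ satisfies
\begin{equation}\label{lin}
H\cC=0,\qquad HJ_cx=-\Pi J_cx=-\kappa'J_rBx\quad\text{for }x\perp\one .
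\end{equation}

Expose the rows in a uniformly random order. At \emph{stage} $k$ there are $k$ unexposed rows. Let $K$ be the union of their tuples, and let $\iota:\F^K\to\F^E$ be the inclusion. Write $\P_k,\E_k$ for conditioning on the exposed rows. Under $\P_k$, the next tuple $T=(a_s)_{s\in\cS}$ is uniform among the tuples of distinct elements of $K$ with the correct types.

If $H_{K^cK^c}$ is invertible, let $G_k$ be its inverse, extended by zero to $\F^E$, and set
\[
\Psi_k=(I-G_kH)\iota,\qquad P_k=(P_n+P_nG_kP_n)_{KK},\qquad \xi_k^e=\Psi_k^*\e_e\quad(e\in E).
\]
These objects depend only on the exposed rows. The Schur complement of $H$ on $K$ is $I-\Pi_{KK}-P_k$, and
\begin{equation}\label{poisson}
f=\Psi_kf_K+G_kHf\quad(f\in\F^E),\qquad H\Psi_k=\iota\,(I-\Pi_{KK}-P_k).
\end{equation}
We often drop the index $k$ and use a prime for stage $k-1$, so that $K'=K\setminus T$. If the \emph{pivot} $I-\rho\rho^T-P_{TT}$ has an inverse $F$, block elimination gives
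\begin{equation}\label{step}
P'=P_{K'K'}+P_{K'T}FP_{TK'},\qquad (\xi^e)'=\xi^e_{K'}+P_{K'T}F\xi^e_T,\qquad G'_{ef}=G_{ef}+(\xi^e_T)^*F\xi^f_T .
\end{equation}
Call a vector in $\F^K$ \emph{balanced} if its sum over each type has modulus at most $C$.

\begin{lemma}\label{proj}
If all earlier pivots are invertible, then $P_k$ is an orthogonal projection of rank $k+\dim\cC-2$. The vectors $\xi^e$, $P\xi^e$ and the columns of $P$ are balanced.
\end{lemma}

\begin{proof}
The first claim holds for $k=n$. Assume it at stage $k$, and consider the spaces
\[
\{x\in\operatorname{Im}P:\ x_T\perp\rho\},\qquad\{x\in\ker P:\ x_T\in\F\rho\}.
\]
Their codimensions in $\operatorname{Im}P$ and $\ker P$ are at most $1$ and $D-1$. On both, $(I-\rho\rho^T)x_T=(Px)_T$, that is, $x_T=FP_{TK'}x_{K'}$. Hence restriction to $K'$ is injective on each, and $P'x_{K'}=(Px)_{K'}$. The two restrictions lie in the eigenspaces of $P'$ for $1$ and $0$, and their dimensions add up to at least $|K'|$. So $P'$ is a projection, with rank one less than that of $P$.

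For $f\in\cC$, \eqref{lin} and \eqref{poisson} give $\Psi f_K=f$ and $Pf_K=((I-\Pi)f)_K$, where $(I-\Pi)f\in\cC$. Taking $f$ to be the indicator of a type proves the second claim.
\end{proof}

\subsection{The pivot}
We measure the diagonal of $P$ by
\[
\delta_a=P_{aa}-q_a,\qquad X=\sum_{a\in K}\delta_a^2,\qquad Y=\sum_{a\in K\text{ of diagonal type}}\delta_a ,
\]
with $Y=0$ if $z=0$. By Lemma \ref{proj}, $|\sum_a\delta_a|\le1$. Let $N=P_{TT}-\diag(q_s)$, with diagonal part $N^{\rm d}$ and off-diagonal part $N^{\rm o}$. The pivot is $F_0^{-1}-N$, where
\[
(F_0)_{ss}=0,\qquad (F_0)_{st}=-\frac1{\sqrt{(1-q_s)(1-q_t)}}\quad(s\ne t).
\]
This follows from $(I-\frac{\one\one^T}{D-1})^{-1}=I-\one\one^T$. The vanishing diagonal of $F_0$ is the reason for our choice of the weights $q_s$. Define
\[
\eps_s^2=\|N\|_{\HS}^2-\delta_{a_s}^2,\qquad \chi=\|N^{\rm o}\|_{\HS}+\sum_{s\ne t}|\delta_{a_s}\delta_{a_t}| .
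\]
From now on $k$ exceeds a large constant. Since the columns of $P$ have norm at most one,
\begin{equation}\label{mom}
\E_k(\eps_s^2\mid a_s)+\E_k\|N\|^2\le \frac{C(1+X)}k,\qquad \E_k\chi^2\le\frac Ck+\frac{CX^2}{k^2}.
\end{equation}
Call the step \emph{regular} if at most one entry of $N$ on or above the diagonal has modulus larger than a small constant $c_0$. We stop the process at an irregular step. For the purpose of estimates, we then put $F=0$ in \eqref{step}.

\begin{lemma}\label{pivot}
On a regular step the pivot is invertible and $\|F\|\le C$. A step is irregular with $\P_k$-probability at most $C(1+X)^2/k^2$. On every step, for $s\in\cS$ and $p\in\F^{\cS}$,
\begin{gather}
\|(F-F_0)\e_s\|+\|NF_0\e_s\|\le C\eps_s,\label{F1}\\
|p^*(F-F_0-F_0NF_0)p|\le C\sum_s|p_s|^2\eps_s^2,\label{F2}\\
\|F-F_0-F_0N^{\rm d}F_0\|\le C\chi .\label{F3}
\end{gather}
\end{lemma}

\begin{proof}
If the only nonzero entry of $N$ is diagonal, then $\det(I-F_0N)=1$. If the only nonzero entries are $N_{st}$ and $N_{ts}$, then $\det(I-F_0N)=|1-(F_0)_{st}N_{st}|^2$. In that case $|N_{st}|^2\le q_sq_t$, because $P_{TT}$ is positive semidefinite, and so $|(F_0)_{st}N_{st}|\le\theta<1$. The first claim follows by compactness if $c_0$ is small.

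At most $CX$ diagonal deviations exceed $c_0$ in modulus, and so do at most $C$ entries in each column of $P$. Counting the ways in which $T$ can contain two such entries gives the probability bound.

On an irregular step, $\eps_s\ge c_0$ for all $s$ and $\chi\ge c_0^2$, so the three inequalities are trivial. On a regular step, use
\[
F-F_0=FNF_0=F_0NF_0+F_0NFNF_0 .
\]
The vector $F_0\e_s$ vanishes at $s$, so $\|NF_0\e_s\|\le C\eps_s$. This gives \eqref{F1} and \eqref{F2}. Finally $NFN=N^{\rm d}FN^{\rm d}+O(\chi)$. Every entry $\delta_{a_s}\delta_{a_t}F_{st}$ is $O(\chi)$; for $s=t$ we use $|F_{ss}|\le C\eps_s$. This gives \eqref{F3}.
\end{proof}

\subsection{Stability of the diagonal}
Put $\alpha=(1-\theta)/8$.

\begin{lemma}\label{lyap}
There is $c_1>0$ such that $\Phi=X+c_1\sqrt{1+Y^2}$ satisfies
\[
\E_k\Phi'\le\Big(1-\frac{2\alpha}k\Big)\Phi+\frac Ck\qquad\text{whenever }X+|Y|\le k^{1/4}.
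\]
\end{lemma}

\begin{proof}
For $b\in K$, let $p^b=(P_{a_sb})_s$ if $b\notin T$ and $p^b=0$ otherwise. Then $\Delta_b=(p^b)^*Fp^b$ is the increment of $\delta_b$ when $b\notin T$. Put $\bar\delta_t=\E_k\delta_{a_t}$. Thus $\bar\delta_0=Y/k$, and $\bar\delta_t=-Y/(kd)+O(1/k)$ for $t\ge1$.

\emph{Step 1: the mean increment.} We claim that
\begin{equation}\label{mean}
\E_k\Delta_b=\sum_t\bar\delta_t\sum_{s\ne t}\frac{\E_k|p^b_s|^2}{(1-q_s)(1-q_t)}+O\Big(\frac{1+X}{k^2}\Big).
\end{equation}
Write $p=p^b$, and note that $\E_k|p_s|^2\le1/k$. By \eqref{F2} and \eqref{mom} we may replace $F$ by $F_0+F_0N^{\rm d}F_0+F_0N^{\rm o}F_0$. Columns of $P$ are balanced, so $\E_k\bar p_sp_t=O(k^{-2})$ for $s\ne t$. This disposes of $F_0$.

The second matrix contributes $\sum_t\E_k\,\delta_{a_t}|(F_0p)_t|^2$. On the event $b\notin T$, the factor $(F_0p)_t$ does not involve $a_t$, and averaging $\delta_{a_t}$ over $a_t$ gives $\bar\delta_t+O(1/k)$. This produces the main term of \eqref{mean}.

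The third matrix contributes terms $\E_k\,\bar p_sP_{a_ta_{t'}}p_{s'}$ with $t\ne t'$, $s\ne t$ and $s'\ne t'$. If one of $t,t'$ lies outside $\{s,s'\}$, we average over that slot first. By balancedness this gives a factor $O(1/k)$, so the term is $O(k^{-2})$. Otherwise $s=t'$ and $s'=t$. The term is then $O(k^{-2})$ times a sum $\sum P_{ab}P_{aa'}\overline{P_{a'b}}$ over distinct $a,a'\ne b$ of prescribed types. This sum is bounded because $\|P\|\le1$. So \eqref{mean} holds.

\emph{Step 2: the drift of $X$.} By \eqref{F3},
\[
\Delta_b=\sum_s\beta_s|p^b_s|^2+O\Big(\chi\|p^b\|^2+\sum_{s\ne t}|p^b_sp^b_t|\Big),\qquad \beta_s=\sum_{t\ne s}\frac{\delta_{a_t}}{(1-q_s)(1-q_t)} .
\]
We have $\sum_b\|p^b\|^4\le C$, $\E_k\chi^2\le C/k$, and $\E_k\sum_b|p^b_sp^b_t|^2\le C/k$ for $s\ne t$. So the squared errors, summed over $b$, have mean $O(1/k)$. The same holds for the cross terms in the square of the main sum. For its diagonal terms we use
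\[
\sum_b|p^b_s|^4\le P_{a_sa_s}^2(1-P_{a_sa_s})^2\le q_s^2(1-q_s)^2+C|\delta_{a_s}| .
\]
Our hypothesis gives $\E_k\beta_s^2|\delta_{a_s}|\le C(X/k)^{3/2}\le C/k$, and $\E_k\delta_{a_t}\delta_{a_{t'}}=O(1/k)$ for $t\ne t'$. Since $\sum_{s\ne t}q_s=1-q_t$ and $\sum_t\E_k\delta_{a_t}^2=X/k$, we get
\[
\E_k\sum_b\Big(\sum_s\beta_s|p^b_s|^2\Big)^2\le\sum_t\E_k\delta_{a_t}^2\sum_{s\ne t}\frac{q_s^2}{(1-q_t)^2}+\frac Ck\le\frac{\theta X+C}k .
\]
Hence $\E_k\sum_b\Delta_b^2\le((\theta+4\alpha)X+C)/k$. By \eqref{mean}, $\sum_b|\delta_b\,\E_k\Delta_b|\le C\sqrt{kX}\,k^{-7/4}\le C/k$. Each $b$ lies in $T$ with probability $1/k$, so
\begin{equation}\label{Xdrift}
\E_kX'=\Big(1-\frac1k\Big)X+2\sum_b\delta_b\,\E_k\Delta_b+\E_k\sum_b\Delta_b^2\le\Big(1-\frac{4\alpha}k\Big)X+\frac Ck .
\end{equation}
For $z=0$ this completes the proof.

\emph{Step 3: the drift of $Y$.} In this step, sums over $b$ run over the diagonal type, so that $Y'-Y=-\delta_{a_0}+\sum_b\Delta_b$. Write $\sum_b\E_k|p^b_s|^2=\lambda_sq_s(1-q_s)$. Then $\lambda_1=\dots=\lambda_d$ and $0\le\lambda_s\le1+C\sqrt{X/k}$. Summing \eqref{mean} and using $dq_1=1-q_0$ gives
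\[
\E_k(Y'-Y)=-\frac Yk\Big(1-\frac{q_0}{1-q_1}(\lambda_1-\lambda_0)\Big)+O\Big(\frac{1+X}k\Big).
\]
For large $k$, the factor multiplying $-Y/k$ is at least $4\alpha$.

Next, $\sum_b\Delta_b$ is the trace of $F\sum_bp^b(p^b)^*$. The matrix $\sum_bp^b(p^b)^*$ is bounded. Its off-diagonal entries have second moment $O(1/k)$, because the columns of $\sum_bP\e_b\e_b^*P$ have norm at most one. Together with $|F_{ss}|\le C\eps_s$, this gives $\E_k(Y'-Y)^2\le C(1+X)/k$.

The function $\phi(y)=\sqrt{1+y^2}$ satisfies $|\phi'|\le1$, $\phi''\le1$ and $y\phi'(y)\ge\phi(y)-1$. Therefore
\[
\E_k\phi(Y')\le\Big(1-\frac{4\alpha}k\Big)\phi(Y)+\frac{C(1+X)}k .
\]
Adding a small multiple of this inequality to \eqref{Xdrift} proves the lemma.
\end{proof}

\subsection{Estimates for the approximate inverse}
Write $[\xi]=(1+\|\xi\|^2)^{1/2}$.

\begin{lemma}\label{bil}
Assume $X\le k^{1/4}$. Let $\Omega$ be a $D\times D$ matrix depending on $T$, with $|\Omega_{ss}|\le C\eps_s$ and $\|\Omega-\Omega_0\|\le C\|N\|$ for a constant matrix $\Omega_0$. For balanced vectors $\xi,\zeta$ determined by the exposed rows,
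\[
|\E_k\,\zeta_T^*\Omega\xi_T|\le Ck^{-5/4}[\xi][\zeta],\qquad \E_k|\zeta_T^*\Omega\xi_T|^2\le Ck^{-3/2}[\xi]^2[\zeta]^2 .
\]
\end{lemma}

\begin{proof}
For a diagonal term, condition on $a_s$ and use $\E_k(\eps_s^2\mid a_s)\le Ck^{-1/2}$, together with $\E_k|\zeta_{a_s}\xi_{a_s}|^m\le k^{-1}\|\xi\|^m\|\zeta\|^m$ for $m=1,2$. For $s\ne t$ we have
\[
\E_k|\zeta_{a_s}\xi_{a_t}|^2\le Ck^{-2}\|\xi\|^2\|\zeta\|^2,\qquad|\E_k\bar\zeta_{a_s}\xi_{a_t}|\le Ck^{-2}[\xi][\zeta].
\]
The contribution of $(\Omega-\Omega_0)_{st}$ to the mean is bounded by Cauchy--Schwarz and \eqref{mom}.
\end{proof}

\begin{theorem}\label{elim}
For $C\le k\le n$ there is an event $\cE_k$ of probability at least $1-Ck^{-\alpha}$ on which all pivots leading to stage $k$ are invertible, and such that
\begin{gather}
\E\,1_{\cE_k}\sum_{e\in E}[\xi^e_k]^4\le Cn,\qquad \E\,1_{\cE_k}\|G_k\|_{\HS}^2\le \frac{Cn^2}{\sqrt k},\label{E1}\\
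\E\,1_{\cE_k}\sum_{i\ \mathrm{exposed}}\|(G_k)_{T_iT_i}-F_0\|^2\le\frac{Cn}{\sqrt k}.\label{E2}
\end{gather}
\end{theorem}

\begin{proof}
Let $\cE_k$ be the event that all steps leading to stage $k$ are regular and $\Phi_l\le l^\alpha$ for $k\le l\le n$. Initially $\delta_e=O(1/n)$, so $\Phi_n\le C$. On $\cE_l$, Lemma \ref{lyap} applies and gives
\[
\E_l\,(l-1)^{-\alpha}\Phi_{l-1}\le l^{-\alpha}\Phi_l+Cl^{-1-\alpha}.
\]
By optional stopping, the probability that the process first fails through $\Phi_l>l^\alpha$, for some $l\ge k$, is at most $Ck^{-\alpha}$. By Lemma \ref{pivot}, it first fails through an irregular step with probability at most $C\sum_{l>k}l^{2\alpha-2}$. This proves the bound on $\P(\cE_k)$.

Let $\xi=\xi^e$. From \eqref{step} and $P^2=P$,
\[
\|\xi'\|^2-\|\xi\|^2=2\operatorname{Re}\,(P\xi)_T^*F\xi_T+\xi_T^*\Omega\xi_T,\qquad \Omega=F(P_{TT}-P_{TT}^2)F-P_{TT}F-FP_{TT}-I .
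\]
By \eqref{F1}, $F\e_s=F_0\e_s+O(\eps_s)$ and $P_{TT}F\e_s=\diag(q_t)F_0\e_s+O(\eps_s)$. Hence
\[
\Omega_{ss}=\sum_{t\ne s}\frac{q_t}{1-q_s}-1+O(\eps_s)=O(\eps_s).
\]
So Lemma \ref{bil} applies to both $F$ and $\Omega$. On $\cE_l$ it gives $\E_l[\xi']^4\le(1+Cl^{-5/4})[\xi]^4$. The product of these factors is bounded, and so $\E1_{\cE_l}[\xi^e_l]^4\le C$ for all $e$ and $l$. This is the first bound in \eqref{E1}.

Now fix $e,f\in E$. Multiply the increment of $G_{ef}$ in \eqref{step} at stage $l$ by $1_{\cE_l}$, and split it into its conditional mean and a martingale difference. By Lemma \ref{bil} and the bound just proved, these have $L^2$ norms at most $Cl^{-5/4}$ and $Cl^{-3/4}$. Their sum over $l>k$ therefore has $L^2$ norm at most $Ck^{-1/4}$. This gives the second bound in \eqref{E1}.

Finally, suppose that $T$ is exposed by a regular step at stage $l$. Just afterwards, $G_{TT}=F$ and $\|\xi^e\|\le C$ for $e\in T$. Restarting the preceding argument from this moment, the later increments of $G_{TT}$ have total $L^2$ norm at most $Ck^{-1/4}$. Since $\E_l\|F-F_0\|^2\le Cl^{-1/2}$ on $\cE_l$, summing over $l$ gives \eqref{E2}.
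\end{proof}

\section{Entropy and the law of almost null vectors}

Let $V,U\in\F^{n\times r}$. We view $V_j\in\F^r$ as a label of column $j$, and $U_i$ as a label of row $i$. For a fixed configuration, the \emph{row star} of $(V,U)$ is the random vector
\[
\big((V_{j(i,s)})_{s\in\cS},\,U_i\big),
\]
where $i$ is uniform in $[n]$ and the ordinary slots are listed in uniformly random order. The \emph{column star} is defined symmetrically. Each $V_{j(i,s)}$ has the law of the label of a uniform column.

\begin{proposition}\label{wave}
There are sets $\mathcal T_n$ of configurations, of probability tending to one, with the following property. Fix $r$. Along a sequence $n\to\infty$, take any configurations in $\mathcal T_n$ and any $V,U\in\F^{n\times r}$ with
\[
\|V\|_{\HS}^2+\|U\|_{\HS}^2=O(n),\qquad\|BV\|_{\HS}^2+\|B^*U\|_{\HS}^2=o(n).
\]
Suppose that the row star converges in distribution to $((\mathsf v_s)_s,\mathsf u)$. Then $(\mathsf v_s)_s$ and $\mathsf u$ are independent and $\F$-Gaussian, and $(\kappa w_s\mathsf v_s/\sqrt{q_s})_s$ has covariance $(I-\sqrt q\sqrt q^{\,T})\otimes\operatorname{Cov}(\mathsf v_1)$.
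\end{proposition}

\subsection{Counting labellings}
Consider labellings $x,y:[n]\to\mathbb Z^p$ of the columns and rows with $\sum_j(\|x_j\|^2+\|y_j\|^2)\le n\log n$. Put
\begin{equation}\label{Sigma}
\Sigma(x,y)=\mathsf H(\text{row star})+\mathsf H(\text{column star})-\sum_{s\in\cS}\mathsf H(x_{j(i,s)},y_i),
\end{equation}
where the last terms refer to marginals of the row star.

\begin{lemma}\label{count}
There are sets $\mathcal T_n$ of probability tending to one on which the following holds uniformly. There are $o(n)$ cycles of each fixed length. For each fixed $p$ and all $a\in\R$, at most $e^{an+o(n)}$ such labellings have $\Sigma\le a$.
\end{lemma}

\begin{proof}
Fix the empirical laws $\mu_r,\mu_c$ of the row and column stars, with the slots in their given order. They determine the laws $\mu_0,\mu_1$ of the pair of labels on a diagonal and on an ordinary edge. Choose the sequence of row stars, then a sequence of column stars that agrees with it on the diagonal edges, and then require the random matching to respect the labels. In terms of multinomial coefficients, the expected number of labellings with these laws is
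\[
\binom n{n\mu_r}\binom n{n\mu_c}\binom n{n\mu_0}^{-1}\binom{nd}{nd\mu_1}^{-1},
\]
with the third factor omitted if $z=0$.

By the moment constraint, each law has at most $n^{1-b}$ atoms, for some $b=b(p,d)>0$. So there are $e^{o(n)}$ choices of $(\mu_r,\mu_c)$. By Stirling's formula, the display equals
\[
\exp\big(n[\mathsf H(\mu_r)+\mathsf H(\mu_c)-\mathsf H(\mu_0)-d\,\mathsf H(\mu_1)]+o(n)\big).
\]
Randomizing the order of the slots can only increase the two star entropies. Markov's inequality, and a diagonal argument over $p$ and the cycle length, finish the proof.
\end{proof}

\subsection{A Gaussian field with extremal entropy}

\begin{lemma}\label{noise}
For $\eta>0$ there are $\gamma>0$ and $q_s^\eta\in(0,1)$, with $\sum_sq_s^\eta<1$ and $(\gamma,q^\eta)\to(\kappa,q)$ as $\eta\to0$, such that the following holds for configurations in $\mathcal T_n$. Let $x\in\F^n$ be $\F$-Gaussian with covariance $\eta(B^*B+\eta^2)^{-1}$. The empirical law of $(x_{j(i,s)})_s$ converges in probability to that of an $\F$-Gaussian vector $(\mathsf x_s)_s$, with
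\begin{gather}
\operatorname{Cov}\Big(\big(w_s\mathsf x_s/\sqrt{q_s^\eta}\big)_s\Big)=\gamma^{-1}\big(I-\sqrt{q^\eta}\sqrt{q^\eta}^{\,T}\big),\label{cov}\\
\lim_{n\to\infty}\frac1nh(x)=h\big((\mathsf x_s)_s\big)-(D-1)h(\mathsf x_1).\label{bethe}
\end{gather}
\end{lemma}

\begin{proof}
The bipartite graph converges locally to the $D$-regular tree with edge weights $w_s$. By polynomial approximation, local entries of continuous functions of $B^*B$ converge, at all but $o(n)$ sites, to their values on the tree. The covariance has bounded norm, so the field at two independent random stars is asymptotically independent. This gives convergence of the empirical law.

On the tree, consider the resolvent of $\left(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right)$ at $\mathrm i\eta$. Its diagonal entries equal $\mathrm i\gamma$, and they equal $\mathrm ib_s$ after the edge in slot $s$ is removed, where $\gamma,b_s>0$ and
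\[
\gamma^{-1}=\eta+\sum_t|w_t|^2b_t,\qquad b_s^{-1}=\gamma^{-1}-|w_s|^2b_s .
\]
The Schur complement formula gives $\E|\mathsf x_s|^2=\gamma$ and $\E\,\mathsf x_s\bar{\mathsf x}_t=-\gamma b_sb_t\bar w_sw_t$ for $s\ne t$. Put $q_s^\eta=\gamma|w_s|^2b_s$. Then
\begin{equation}\label{qeta}
q_s^\eta(1-q_s^\eta)=\gamma^2|w_s|^2,\qquad\sum_sq_s^\eta=1-\eta\gamma,
\end{equation}
and \eqref{cov} follows.

Since $\gamma\le1/2$, we have $\sum q^\eta_s\to1$ as $\eta\to0$. This identifies the limit for $z=0$. For $z\ne0$, the inequality $1-q_0^\eta>dq_1^\eta$ and \eqref{qeta} give $q_0^\eta<|z|^2/d<1$. Every limit point $q^0$ therefore satisfies $q^0_0+dq^0_1=1$ and $dq^0_0=|z|^2(1-q^0_1)$, and so equals $q$.

Finally, the limit of $\frac1n\log\det(B^*B+\eta^2)$ is $-2\log\gamma+\sum_s\log(1-q_s^\eta)$. Indeed, both expressions are $2\log\eta+o(1)$ as $\eta\to\infty$, and both have derivative $2\gamma$. For the second one this follows from \eqref{qeta}, which gives $\dot q^\eta_s/(1-q^\eta_s)=2\dot q^\eta_s-2q^\eta_s\dot\gamma/\gamma$. On the other hand, \eqref{cov} and \eqref{qeta} give
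\[
\gamma^{-(D-1)}\det\operatorname{Cov}\big((\mathsf x_s)_s\big)=\frac{\eta\gamma^2}{\prod_s(1-q_s^\eta)} .
\]
Comparing the two formulas proves \eqref{bethe}.
\end{proof}

\subsection{Proof of Proposition \ref{wave}}
\begin{proof}
Pass to a subsequence on which the column star also converges. The limits have finite second moments, and $\sum_sw_s\mathsf v_s=0$.

\emph{Step 1: an entropy inequality.} Fix $\tau,\eta>0$. Add to each of the $r$ columns of $V$ an independent copy of $\sqrt\tau x$, with $x$ as in Lemma \ref{noise}. Do the same for $U$, with $B^*$ in place of $B$. Call the results $\widehat V,\widehat U$. The laws of their stars converge in probability to those of vectors $((X_s)_s,Y)$ and $((Y_s)_s,X)$, which are the original limits plus independent Gaussian noise. Let $\Sigma^*$ be the expression \eqref{Sigma} for these limits, with $h$ in place of $\mathsf H$.

Put $p=\dim_\R\F^r$, and round all labels to a grid of mesh $\eps$. On a lattice, entropy is continuous under weak convergence with bounded second moments. So $\Sigma$ of the rounded labelling converges in probability to a constant. As $\eps\to0$, this constant is $\Sigma^*+2p\log(1/\eps)+o(1)$.

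The pair $(\widehat V,\widehat U)$ is a shifted Gaussian vector. Hence any set containing it with probability at least $1/2$ has volume at least $e^{h(\widehat V,\widehat U)-o(n)}$, and meets at least $\eps^{-2pn}e^{h(\widehat V,\widehat U)-o(n)}$ grid cubes. By Lemma \ref{count}, $\Sigma^*\ge\lim\frac1nh(\widehat V,\widehat U)$. By \eqref{bethe}, this lower bound is exactly the value of $\Sigma^*$ for the noise alone.

All $X_s$ have the law of $X$, and all $Y_s$ have the law of $Y$. With $\mathsf I_s=\mathsf I(X_s;Y)=\mathsf I(Y_s;X)$, we can therefore write
\begin{align*}
\Sigma^*={}&\big[h((X_s)_s)-(D-1)h(X)\big]+\big[h((Y_s)_s)-(D-1)h(Y)\big]\\
&-\mathsf I((X_s)_s;Y)-\mathsf I((Y_s)_s;X)+\sum_s\mathsf I_s .
\end{align*}
Use the coordinates $w_sX_s/\sqrt{q^\eta_s}$. By \eqref{cov} and $\sum w_s\mathsf v_s=0$, their component along $\sqrt{q^\eta}$ is pure noise, independent of the other components and of $Y$. Its entropy cancels in the comparison with the noise alone. We remove it, do the same for the column star, and let $\eta\to0$. The remaining noise stays nondegenerate, so all entropies converge.

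In the limit, $Z=(w_sX_s/\sqrt{q_s})_s$ lies in $\mathcal H=\sqrt q^{\,\perp}\otimes\F^r$. It is the sum of $(w_s\mathsf v_s/\sqrt{q_s})_s$ and an independent isotropic Gaussian vector in $\mathcal H$, with variance $\tau/\kappa$ in each direction. Define $Z'$ in the same way from the column star.

Let $f_s$ be the normalized projection of $\e_s$ onto $\sqrt q^{\,\perp}$, and put $Q_s=f_sf_s^T\otimes I$. Then $\sum_s(1-q_s)Q_s=I$ on $\mathcal H$. By \eqref{q}, the coordinate of $Z$ along $f_s$ is $w_sX_s/(\kappa|w_s|)$. The deficit
\[
\mathcal D(Z)=\sum_s(1-q_s)h(Q_sZ)-h(Z)
\]
is nonnegative by \eqref{BL}, and it vanishes for the noise alone. Since $\sum(1-q_s)=D-1$, our inequality becomes
\begin{equation}\label{ent}
\mathcal D(Z)+\mathcal D(Z')+\mathsf I(Z;Y)+\mathsf I(Z';X)\le\sum_s\mathsf I_s\qquad\text{for all }\tau>0 .
\end{equation}

\emph{Step 2: Gaussianity.} Apply \eqref{ent} with $U$ replaced by $0$. All information terms vanish, so $\mathcal D(Z)=0$ for every $\tau$. By de Bruijn's identity, $\mathsf J(Z)=\sum_s(1-q_s)\mathsf J(Q_sZ)$.

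Let $\varphi$ be the logarithm of the smooth positive density of $Z$, viewing $\mathcal H$ as a real space. The score of $Q_sZ$ is $\E(Q_s\nabla\varphi(Z)\mid Q_sZ)$, so $\mathsf J(Q_sZ)\le\E\|Q_s\nabla\varphi(Z)\|^2$. The right sides, weighted by $1-q_s$, add up to $\mathsf J(Z)$. Thus equality holds for every $s$, and $Q_s\nabla\varphi(x)$ depends only on $Q_sx$. So the Hessian of $\varphi$ commutes with every $Q_s$.

The vectors $f_s$ span $\sqrt q^{\,\perp}$, and no two are orthogonal. The Hessian therefore has the form $I\otimes O(x)$. In an orthonormal basis of $\sqrt q^{\,\perp}$, its off-diagonal blocks vanish, so its $m$-th diagonal block depends only on the $m$-th block of variables. There are $D-1\ge2$ diagonal blocks and they coincide, so $O$ is constant. Hence $Z$ is Gaussian, with real covariance of the form $I\otimes O'$. Dividing characteristic functions, the same holds for $(w_s\mathsf v_s/\sqrt{q_s})_s$.

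The $\mathsf v_s$ have a common law and $\sum w_s=d-z\ne0$, so their mean is zero. The form of the covariance shows that the vectors $w_s\mathsf v_s/|w_s|$ also have a common law. For $z\notin\R$ this forces $\E\,\mathsf v_1\mathsf v_1^T=0$, which gives circular symmetry. This proves the statement about $(\mathsf v_s)_s$. By symmetry, $\mathcal D(Z')=0$ and $\mathsf u$ is $\F$-Gaussian.

\emph{Step 3: independence.} Apply \eqref{BL} conditionally on $Y$, and subtract it from the equality $\mathcal D(Z)=0$. This gives $\mathsf I(Z;Y)\ge\sum(1-q_s)\mathsf I_s$, and likewise for $\mathsf I(Z';X)$. By \eqref{ent},
\[
\sum_s(1-2q_s)\,\mathsf I_s\le0 .
\]
If all $q_s<1/2$, then all $\mathsf I_s$ vanish. Otherwise $z\ne0$ and $q_0\ge1/2$. Both information terms on the left of \eqref{ent} are at least $\mathsf I_0$, so $\mathsf I_0\le d\,\mathsf I_1$. The last display then gives $2d(1-q_0-q_1)\mathsf I_1\le0$, and again all $\mathsf I_s$ vanish. Now \eqref{ent} yields $\mathsf I(Z;Y)=0$. Letting $\tau\to0$ completes the proof.
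\end{proof}

\section{Random switchings and the limit law}

Both $B$ and $B^*$ preserve $\one^\perp$, and $B\one=(d-z)\one$. Let $0\le\sigma_1\le\dots\le\sigma_{n-1}$ be the singular values of $B|_{\one^\perp}$ multiplied by $\kappa n$. Let $v_l,u_l$ be corresponding orthogonal right and left singular vectors of norm $\sqrt n$. Put
\[
r_L=\#\{l:\sigma_l\le L\},\qquad R_L=\kappa\sum_{l>r_L}\sigma_l^{-1}v_lu_l^* .
\]
When $B$ is invertible,
\begin{equation}\label{inv}
B^{-1}=\kappa\sum_{l\le r_L}\sigma_l^{-1}v_lu_l^*+R_L+\frac{\one\one^T}{n(d-z)} .
\end{equation}

\subsection{The structure of the inverse}

\begin{proposition}\label{struct}
The following hold for a uniform configuration, and hence for $A_n$.
\begin{enumerate}
\item The variables $\sum_{l>L}\sigma_l^{-2}$ and $\|R_L\|_{\HS}/n$ are negligible. For each $L$, the sequence $r_L$ is tight.
\item Fix $L$. Given the configuration, consider the law of the row star of $(v_l,u_l)_{l\le r_L}$. Its L\'evy--Prokhorov distance from the Gaussian law of Proposition \ref{wave} with $\operatorname{Cov}(\mathsf v_1)=\operatorname{Cov}(\mathsf u)=I$ tends to zero in probability.
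\item For a uniform row $i$ and each $s$, the variable $w_s(R_L)_{j(i,s),i}-q_s$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on the event $\cE_k$ of Theorem \ref{elim}, with $k$ large and fixed. By \eqref{lin} and \eqref{poisson},
\begin{equation}\label{rep}
J_cx=\Psi(J_cx)_K-\kappa'GJ_rBx\qquad(x\perp\one).
\end{equation}

(i) The vectors $x\perp\one$ with $(J_cx)_K=0$ form a subspace of $\one^\perp$ of codimension at most $kD$. On it, $B$ has the left inverse $-\kappa'J_c^*GJ_r$. By interlacing, $\sum_{l>kD}\sigma_l^{-2}\le C\|G\|_{\HS}^2/n^2$. With \eqref{E1}, this proves the first claim and the tightness of $r_L$. For $R_L$, use
\[
\frac{\|R_L\|_{\HS}^2}{\kappa^2n^2}=\sum_{l>r_L}\sigma_l^{-2}\le\frac1L+\sum_{l>L}\sigma_l^{-2}.
\]

(ii) Given the configuration, $K$ belongs to $k$ uniformly chosen rows, so $\|(J_cv_l)_K\|^2$ has conditional mean $k$. Take $x=v_l$ with $l\le r_L$ in \eqref{rep}. The sum of the fourth powers of the moduli of the entries of the first term is at most $\|(J_cv_l)_K\|^4\sum_e\|\xi^e\|^4$. The second term has norm at most $CL\|G\|/\sqrt n$. By \eqref{E1}, $J_cv_l$ is thus the sum of a vector with tight empirical fourth moment and a vector whose empirical second moment is arbitrarily small for large $k$.

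Consequently, for each $\eps>0$ there is $b$ such that, for large $n$, with probability at least $1-\eps$,
\begin{equation}\label{UI}
\frac1n\sum_{l\le r_L}\sum_j|v_l(j)|^2\,1_{\{|v_l(j)|>b\}}\le\eps .
\end{equation}
The same holds for $u_l$, since $B^T$ has the law of $B$.

Suppose that (ii) fails. Apply \eqref{UI} with a summable sequence of small $\eps$. We can then select configurations in $\mathcal T_n$ along which the distance stays bounded away from zero, $r_L$ is constant, and the squared entries of the vectors are uniformly integrable. Proposition \ref{wave} applies to every limit point. By orthogonality and uniform integrability, both covariances equal $I$. This is a contradiction.

(iii) Put $\Lambda=\kappa'(I-(I-\Pi)G)J_r$. Applying $I-\Pi$ to \eqref{rep} and adding $\Pi J_cx=\kappa'J_rBx$, we get $J_cx=\Lambda Bx+(I-\Pi)\Psi(J_cx)_K$. Let $Q=I-BR_L$, an orthogonal projection of rank $r_L+1$. Taking $x$ to be the columns of $R_L$ gives
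\begin{equation}\label{three}
J_cR_L=\Lambda-\Lambda Q+\Xi,\qquad \Xi=\sum_{a\in K}(I-\Pi)\psi_a\,y_a^*,
\end{equation}
where $\psi_a=\Psi\e_a$ and $y_a=R_L^*J_c^*\e_a$. We evaluate the three terms at the position $(e(i,s),i)$. For the first two, we let $n\to\infty$ and then $k\to\infty$, with $L$ fixed.

By \eqref{E2}, the entry of $\Lambda$ tends in probability to
\[
\kappa'\big(\rho-(I-\rho\rho^T)F_0\rho\big)_s=\frac{\kappa q_s}{\sqrt{1-q_s}} .
\]
Here we used $(F_0\rho)_s=-1/\rho_s$. The entry of $\Lambda Q$ has mean modulus, over $i$, at most $\sqrt{r_L+1}\,\|\Lambda\|_{\HS}/n$. This tends to zero in probability by \eqref{E1}.

It remains to treat $\Xi$. Write $(I-\Pi)\psi_a=P_n\psi_a+H\psi_a$. By \eqref{poisson}, $H\psi_a$ is supported on $K$ and has norm at most one. Also $P_n\psi_a=J_cx_a+f_a$, where $x_a\perp\one$, $f_a\in\cC$ and $\Pi f_a=0$. Applying $\Pi$ gives $\|Bx_a\|\le C$. Since $R_LB$ is an orthogonal projection, $\|B^*y_a\|\le1$. By \eqref{E1} and (i), the norms of $x_a$, $f_a$ and $y_a$, divided by $\sqrt n$, are tight for fixed $k$ and $L$. For $y_a$ we again use that $K$ is random.

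Proposition \ref{wave} thus shows that $(x_a(j(i,s)))_a$ and $(y_a(i))_a$ are asymptotically independent under the choice of $i$. Each $f_a$ is constant on each type. So $\Xi_{e(i,s),i}$ has asymptotically the same law as $\Xi_{e(i,s),i'}$, where $i'$ is an independent uniform row. The latter has conditional second moment at most $\|\Xi\|_{\HS}^2/n^2$, and \eqref{three} gives $\|\Xi\|_{\HS}\le\|R_L\|_{\HS}+\|\Lambda\|_{\HS}$. By (i), the entry of $\Xi$ tends to zero in probability as $n$, then $k$, then $L$ tend to infinity.

Multiplying \eqref{three} by $|w_s|/\sqrt{q_s}=\sqrt{1-q_s}/\kappa$ now proves (iii).
\end{proof}

\subsection{Invertibility}
From now on the configuration is uniform among the simple ones. Choose distinct rows $i_1,i_2,\dots$ uniformly, and list their ordinary slots in random order. The \emph{switching} exchanges $e(i_1,1)$ and $e(i_2,1)$. It is an involution, and it preserves simplicity with probability $1-O(1/n)$. Hence the configurations before and after it form an exchangeable pair, up to an error $o(1)$ in total variation.

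\begin{lemma}\label{invert}
The matrix $B$ is invertible with probability tending to one.
\end{lemma}

\begin{proof}
Put $j_a=j(i_a,1)$. The switching replaces $B$ by $B'=B+(\e_{i_1}-\e_{i_2})(\e_{j_2}-\e_{j_1})^T$. Let $\nu,\nu'$ be the nullities of $B,B'$. All statements below hold outside an event of probability $o(1)$.

Suppose that $\nu\ge1$. By Proposition \ref{struct}(ii), $u_1(i_1)\ne u_1(i_2)$ and $v_1(j_1)\ne v_1(j_2)$. So $\nu'=\nu-1$.

Suppose that $\nu=0$. Then $\det B'/\det B=1+(\e_{j_2}-\e_{j_1})^TB^{-1}(\e_{i_1}-\e_{i_2})$. By \eqref{inv} and Proposition \ref{struct}(i),(iii), up to a negligible error this equals
\[
1-2q_1+2\kappa\sum_{l\le r_L}\sigma_l^{-1}g_l\bar h_l ,\qquad g_l=\frac{v_l(j_2)-v_l(j_1)}{\sqrt2},\quad h_l=\frac{u_l(i_1)-u_l(i_2)}{\sqrt2}.
\]
Given the configuration, the $g_l,h_l$ are asymptotically independent standard $\F$-Gaussians. For exact Gaussians, conditionally on $h$, the expression is Gaussian with mean $1-2q_1\ge1/3$. So it has modulus at most $\eps$ with probability at most $C\eps$, whatever the $\sigma_l$ are. This bound persists in the limit. Indeed, along a subsequence either the coefficients $\sigma_l^{-1}$ converge, or the sum tends to infinity in probability. Hence $\nu'=0$.

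In both cases $\nu'=\max(\nu-1,0)$. By exchangeability also $\nu=\max(\nu'-1,0)$, and so $\nu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Fix $k\ge3$. In $\F^k\otimes\F^{\cS}$ consider the subspaces $W=\F^k\otimes\sqrt q$ and
\[
\mathcal V=\Big\{\big(w_sx_{j(i_a,s)}/\sqrt{q_s}\big)_{a\le k,\,s\in\cS}\ :\ (Bx)_i=0\text{ for all }i\notin\{i_1,\dots,i_k\}\Big\}.
\]
Identify $W$ with $\F^k$. The $W$-component of the displayed vector is then $((Bx)_{i_a})_a$. By Lemma \ref{invert} we may assume that $B$ is invertible. Then $\mathcal V$ is the graph of a linear map $\Theta:W\to W^\perp$.

\emph{Step 1: rotational symmetry.} Let $\hat g_l$ be the projection onto $W^\perp$ of the vector $(\kappa w_sv_l(j(i_a,s))/\sqrt{q_s})_{a,s}$, and let $\hat h_l=(u_l(i_a))_a$. By \eqref{inv}, the difference
\[
\Theta-\sum_{l\le r_L}\sigma_l^{-1}\hat g_l\hat h_l^*
\]
is negligible. Indeed, $(R_L)_{j(i_a,s),i_b}$ is negligible for $a\ne b$ by Proposition \ref{struct}(i). By part (iii), the entries with $a=b$ produce a vector of $W$, up to a negligible error. By part (ii), given the configuration, the $\hat g_l,\hat h_l$ are asymptotically independent standard $\F$-Gaussian vectors $g_l\in W^\perp$, $h_l\in W$.

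We do not yet know that $\sigma_1^{-1}$ is tight. So we must check that replacing $\hat g_l,\hat h_l$ by $g_l,h_l$ changes the law of the graph by $o(1)$, uniformly in the $\sigma_l$. Fix the value $r$ of $r_L$. By the Cauchy--Binet formula, the Pl\"ucker vector of the graph is
\[
\sum_{S\subset[r],\ |S|\le k}\Big(\prod_{l\in S}\sigma_l^{-1}\Big)\,\omega_S(\hat g,\hat h).
\]
Here $\omega_S$ is a nonzero polynomial map that is linear in $\hat g_l$ for $l\in S$ and does not depend on the other $\hat g_l$. These maps are linearly independent. Given any sequence of values of $(\sigma_l)$, divide by the largest coefficient and pass to a convergent subsequence. The limit is a nonzero polynomial map, so it is almost surely nonzero at a Gaussian point. Hence the two laws of the graph have the same limit, as required.

Taking graphs is Lipschitz in the operator norm. Letting $L\to\infty$, we conclude that the law of $\mathcal V$ is within $o(1)$ of the law of the graph of
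\[
\Theta_\sigma=\sum_l\sigma_l^{-1}g_lh_l^*,
\]
where the Gaussian vectors are independent of $\sigma$. So every limit law of $\mathcal V$ on the Grassmannian is invariant under $U(W)\times U(W^\perp)$. Here $U(\cdot)$ denotes the orthogonal or unitary group, according to $\F$.

\emph{Step 2: uniformity.} The switching does not change the equations $(Bx)_i=0$ that define $\mathcal V$. It therefore replaces $\mathcal V$ by $\pi\mathcal V$, where $\pi$ exchanges the coordinates $(1,1)$ and $(2,1)$. So the closed subgroup $\mathcal G$ of $U(\F^k\otimes\F^{\cS})$ that preserves a given limit law contains $\pi$ and $U(W)\times U(W^\perp)$.

Let $\mathfrak k$ be the Lie algebra of $U(W)\times U(W^\perp)$. Its complement in the full Lie algebra is $\operatorname{Hom}(W,W^\perp)$, an irreducible real representation of that group. So the Lie algebra of $\mathcal G$ is either $\mathfrak k$ or the full algebra. In the first case $\pi$ normalizes $\mathfrak k$, and so permutes its two irreducible subspaces $W$ and $W^\perp$. Their dimensions differ, which forces $\pi W=W$, and this is false. Thus $\mathcal G$ acts transitively on the Grassmannian, and every limit law is uniform.

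A uniform subspace is the column span of a Gaussian matrix. It follows that, in distribution,
\begin{equation}\label{cauchy}
\Theta_\sigma\longrightarrow\Gamma'\Gamma_k^{-1},
\end{equation}
where $\Gamma'$ is an independent standard $\F$-Gaussian $m\times k$ matrix and $m=k(D-1)$.

\emph{Step 3: the singular values.} Given $\sigma$ and the $h_l$, an entry in the first column of $\Theta_\sigma$ is Gaussian with variance at least $\sigma_1^{-2}|h_1(1)|^2$. So \eqref{cauchy} shows that $\sigma_1^{-1}$ is tight. By Proposition \ref{struct}(i), the sequence $(\sigma_l^{-1})_l$ is tight in $\ell^2$. Let $t_1\ge t_2\ge\cdots$ be a subsequential limit in distribution. By \eqref{cauchy}, for every $k\ge3$,
\[
\frac1{\sqrt{mk}}\sum_lt_l\,g_lh_l^*\ \overset{d}{=}\ \frac1{\sqrt{mk}}\,\Gamma'\Gamma_k^{-1}.
\]
Now let $k\to\infty$. On the left, the terms with $l>r$ have conditional mean square Hilbert--Schmidt norm $\sum_{l>r}t_l^2$. By the law of large numbers, the $l$-th largest singular value of the left side therefore tends to $t_l$ in probability.

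By rotational invariance, the singular values of the right side are distributed as those of $m^{-1/2}\Gamma'\Delta$, where $\Delta=\diag\big(1/(\sqrt k\,s_{k+1-l}(\Gamma_k))\big)_{l\le k}$. We have
\[
\E\Big(\big\|\Delta\big(m^{-1}\Gamma'^*\Gamma'-I\big)\Delta\big\|_{\HS}^2\ \Big|\ \Delta\Big)\le\frac{2\|\Delta\|_{\HS}^4}m ,
\]
and $\|\Delta\|_{\HS}$ is tight. Hence $(t_l)_{l\le r}$ is the limit in distribution of $(\Delta_{ll})_{l\le r}$.

This identifies the limit of $(\sigma_l)_{l\le r}$. In particular $\sigma_r$ is tight, so with probability tending to one the singular value $|d-z|$ is not among the $r$ smallest. This proves (i). Part (ii) follows from the tightness of $\sigma_r$ and Proposition \ref{struct}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{product}}
\begin{proof}
Take $z=0$ and write $M=M_n$. Let $O$ be an independent uniform permutation matrix. Since $OA_nO^T$ has the law of $A_n$, the variable $1/s_n(A_nM)$ is distributed as the operator norm of the matrix with columns
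\begin{equation}\label{cols}
\frac{M^{-1}\one}{d\sqrt n},\qquad\frac{\kappa\sqrt n}{\sigma_l}\,M^{-1}Ov_l\quad(1\le l\le n-1).
\end{equation}
For each fixed $x\perp\one$,
\begin{equation}\label{perm}
\E\|M^{-1}Ox\|^2=\frac{\|M^{-1}P_\perp\|_{\HS}^2\,\|x\|^2}{n-1}.
\end{equation}
So the columns with $l>L$ have conditional mean square Hilbert--Schmidt norm at most $Cm_n^2\sum_{l>L}\sigma_l^{-2}$. After division by $m_n$, their contribution is negligible.

Fix $L$, and let $g_1,\dots,g_L$ be independent standard Gaussian vectors in $\R^n$. The empirical laws of $(v_l(j))_{l\le L}$ and of $(g_l(j))_{l\le L}$ converge to the same Gaussian law, together with their second moments. Hence there is a permutation matrix $O_0$, depending on $A_n$ and $g$, such that $\frac1n\sum_l\|v_l-P_\perp O_0g_l\|^2\to0$ in probability. By \eqref{perm}, we may replace $Ov_l$ in \eqref{cols} by $P_\perp OO_0g_l$, with an error $o(m_n)$ in probability. The vectors $OO_0g_l$ are again independent standard Gaussians, and they are independent of $A_n$.

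The same reduction applies to $\widehat A_n$, whose nontrivial singular vectors form a uniform frame in $\one^\perp$. By Theorem \ref{main}, $(\sigma_l)_{l\le L}$ has the same limit law in both models. So the laws of $1/(m_ns_n(A_nM))$ and $1/(m_ns_n(\widehat A_nM))$ are tight and asymptotically equal.

Finally, the reduced matrix has norm at least
\[
\max\Big(\frac{\|M^{-1}\one\|}{d\sqrt n},\ \frac{\kappa\sqrt n}{\sigma_1}\|M^{-1}P_\perp g_1\|\Big).
\]
For any matrix $S\ne0$ we have $\E e^{-\lambda\|Sg_1\|^2}\le(1+2\lambda\|S\|_{\HS}^2)^{-1/2}$, and therefore $\P(\|Sg_1\|\le\eps\|S\|_{\HS})\le C\eps$. Since $\sigma_1$ is tight, $m_ns_n(A_nM)$ is tight as well. Both claims follow.
\end{proof}

\end{document}
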